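# Finite-time blow-up below the ground state energy for NLS with competing nonlinearities: the whole intercritical range, without symmetry or decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bellazzini, Forcella and Georgiev described the ground state energy $I(m)$ of the three-dimensional NLS with a focusing intercritical power and a defocusing lower power. They showed that it is a threshold for finite-time blow-up among data with symmetry or finite variance. We prove that it is such a threshold for all $H^1$ data, in every dimension and for every $0<s_c<1$. Even for a single power this was known only for $s_c\le 1/2$. We also bound the time-averaged kinetic energy of every global solution, and we find the rate at which $I(m)$ approaches its limit.

## 1. Introduction

Consider
$$i\partial_tu+\Delta u=F(u):=\lambda|u|^{q-1}u-|u|^{p-1}u,\qquad x\in\mathbb R^d,\tag{1.1}$$
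where throughout
$$d\ge1,\qquad \lambda\ge0,\qquad 1<q<p,\qquad 0<s_c:=\frac d2-\frac2{p-1}<1 .$$
Write $M=\|u\|_2^2$, $K=\|\nabla u\|_2^2$, $N_r=\|u\|_{r+1}^{r+1}$ and $c_r=\frac{r-1}{r+1}$. The energy, the Pohozaev functional and the ground state energy are
$$E=\frac K2+\frac{\lambda N_q}{q+1}-\frac{N_p}{p+1},\qquad G=K+\frac d2(\lambda c_qN_q-c_pN_p),$$
$$I(m)=\inf\{E(f):f\in H^1,\ M(f)=m,\ G(f)=0\}.$$

Each $u_0\in H^1$ generates a unique maximal solution $u\in C_tH^1\cap C^1_tH^{-1}$. It conserves $M$ and $E$, and $K\to\infty$ at any finite endpoint of its lifespan. By the Strichartz estimates, $u\in L^1_{t,\rm loc}W^{1,s}_x$ for $s=q+1$ and $s=p+1$. See [4, §4.4].

### Previous results

Bellazzini, Forcella and Georgiev [1] proved two theorems about $I$, for $d=3$ and $\lambda=1$.

Their Theorem 1 determines when $I(m)$ is attained. In particular, for $q\ge7/3$ it is attained for every $m$ and decreases to $E(U)$ as $m\to\infty$, where $U$ is the positive static solution. Luo [10] has since proved that the positive solution of given mass is unique.

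Their Theorem 2 says that data with $E<I(M)$ and $G<0$ blow up in finite time under one of three extra hypotheses:

- $|x|u_0\in L^2$;
- $u_0$ is radial;
- $p\le3$, $u_0$ is cylindrically symmetric and $x_3u_0\in L^2$.

These hypotheses go back to Glassey [7], Ogawa–Tsutsumi [12] and Martel [11].

For $\lambda=0$ and general $H^1$ data, Holmer–Roudenko [9] and Du–Wu–Zhang [5] proved that the solution either blows up or is unbounded in infinite time. The conjecture that it always blows up in finite time was proved very recently for $d=p=3$ in [2], and for $0<s_c\le1/2$ in [3]. To my knowledge the range $1/2<s_c<1$ was open, even for $\lambda=0$ and negative energy. This range is $3<p<5$ when $d=3$, and $p>5$ when $d=2$.

### New results

**Theorem A.** Let $u_0\in H^1(\mathbb R^d)\setminus\{0\}$ satisfy $E(u_0)<I(M(u_0))$. If $G(u_0)<0$, the solution of (1.1) blows up in finite time in both time directions. Otherwise it is global.

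The global half is standard. The blow-up half removes all the extra hypotheses of [1] and applies to every datum of negative energy. For $\lambda=0$ it settles the conjecture above in the whole intercritical range. It follows from a statement about arbitrary global solutions.

**Theorem B.** Every $H^1$ solution of (1.1) on $[0,\infty)$ satisfies

1. $\displaystyle\limsup_{t\to\infty}\int_t^{t+1}\|\nabla u(\tau)\|_2^2\,d\tau\le C(d,p,q,\lambda,M,E)$;
2. $\displaystyle\limsup_{t\to\infty}G(u(t))\ge0$.

We also sharpen the description of the threshold in [1, Theorem 1].

**Theorem C.** Let $d=3$, $\lambda=1$ and $7/3\le q<p<5$. As $m\to\infty$,
$$I(m)-E(U)\asymp\begin{cases}m^{-(5-q)/(3q-7)},&7/3<q<3,\\ m^{-1}(\log m)^{-2},&q=3,\\ m^{-1},&q>3.\end{cases}$$
For $q=7/3$ one has $-\log(I(m)-E(U))\asymp m$.

### Method

When $s_c>1/2$, a virial vector field $a$ with $\nabla a\le\mathrm{Id}$ only needs $\operatorname{div}a\ge d-1$ where the solution is large. We cover the points where the solution is large at some time of a given interval by balls. The squares of their radii sum to a small multiple of $\int K\,dt$.

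An optimal transport problem (Section 3) then produces a time-independent field that has the required divergence on these balls and has size $o((\int K\,dt)^{1/2})$. This field is only Lipschitz, so each dyadic frequency is given its own regularization of it (Section 4).

For $s_c\le1/2$ (Section 5) we use slope-constrained projection and logarithmic averaging. These two devices are taken from [3], and I claim no novelty for them. That section gives a self-contained implementation which allows $\lambda>0$.

## 2. Preliminaries

Constants $C,c>0$ depend only on $d,p,q,\lambda,M,E$, unless a subscript indicates further dependence. Since $N_q\le\varepsilon N_p+C_\varepsilon$, conservation of energy gives
$$N_p+N_q\le C(1+K),\qquad N_q\le\varepsilon K+C_\varepsilon,\qquad c_pN_p\ge(p-1)(K/2-E).\tag{2.1}$$
For $j=0,1$ we have $2G+jc_pN_p=2K+d\lambda c_qN_q-(d-j)c_pN_p$. Also, $s_c>j/2$ is equivalent to $(d-j)(p-1)>4$. Hence there are $c_0,C_0>0$ such that
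$$2G\le-c_0K+C_0,\qquad\text{and}\qquad 2G+c_pN_p\le-c_0K+C_0\ \ \text{ if }s_c>\tfrac12.\tag{2.2}$$

Let $\langle f,g\rangle=\int\bar fg$. For a smooth real vector field $b$ that is bounded together with its derivatives, put $A[b]=b\cdot\nabla+\frac12\operatorname{div}b$. If $i\partial_tf+\Delta f=h$ and $f$ is smooth in $x$, integration by parts gives
$$\frac d{dt}\operatorname{Im}\int\bar f\,b\cdot\nabla f=2\operatorname{Re}\int\partial_jb_l\,\partial_j\bar f\,\partial_lf-\frac12\int(\Delta\operatorname{div}b)|f|^2+2\operatorname{Re}\langle h,A[b]f\rangle.\tag{2.3}$$
Repeated indices $j,l$ are summed. For $f\in W^{1,q+1}\cap W^{1,p+1}$,
$$2\operatorname{Re}\langle F(f),A[b]f\rangle=\int\operatorname{div}b\,\big(\lambda c_q|f|^{q+1}-c_p|f|^{p+1}\big).\tag{2.4}$$

## 3. A geometric lemma

Let $d\ge2$. The variational problem below is a discrete case of the barycentric transport problem of Gozlan and Juillet [8]. The statement is in the spirit of the Lipschitz functions that Alberti, Csörnyei and Preiss attach to small sets [13].

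**Lemma 3.1.** Let finitely many points $x_i\in\mathbb R^d$ and radii $\rho_i>0$ be given. Put $R=C_d(\sum\rho_i^2)^{1/2}$, where $C_d$ is a large dimensional constant. There is a convex function $\psi$ with
$$0\le\nabla^2\psi\le\mathrm{Id},\qquad |x-\nabla\psi(x)|\le R,$$
such that, for each $i$, $\nabla\psi$ is constant on a $(d-1)$-dimensional disc $D_i$ with centre $x_i$ and radius $\rho_i$.

*Proof.* If there are no points, take $\psi=|x|^2/2$. Otherwise let $B=\overline B(0,R)$ and $\mu_i=|B|\rho_i^2/\sum_j\rho_j^2$.

Let $\mathcal X$ be the set of families $(\chi_i)$ of nonnegative measurable functions on $B$ with $\sum\chi_i=1$ and $\int\chi_i=\mu_i$. It is nonempty, convex and weak-$*$ compact. Choose $\chi\in\mathcal X$ minimizing
$$\sum_i\mu_i|x_i-y_i|^2,\qquad\text{where } y_i=\mu_i^{-1}\int_By\,\chi_i(y)\,dy.$$
Put $z_i=x_i-y_i$. By the first-order condition, $\chi$ maximizes $\sum_i\int z_i\cdot y\,\tilde\chi_i(y)\,dy$ over $\tilde\chi\in\mathcal X$.

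Thus $\chi$ is an optimal transport plan between Lebesgue measure on $B$ and the weights $\mu_i$ on the index set. By Kantorovich duality [14, Theorem 5.10], there are constants $\gamma_i$ such that $\chi_i$ vanishes a.e. outside
$$C_i=\{y\in B:\ z_i\cdot y+\gamma_i=w(y)\},\qquad w(y):=\max_j(z_j\cdot y+\gamma_j).$$
Each $C_i$ is compact and convex.

Let $\psi(x)=\min_{y\in B}\{w(y)+\frac12|x-y|^2\}$. This is the Moreau envelope of a convex function. Hence it is convex, its gradient is 1-Lipschitz, and $x-\nabla\psi(x)\in B$ is the minimizing point. If $y\in C_i$, then $z_i$ is a subgradient of $w$ at $y$, so $y$ is the minimizer for $x=y+z_i$. Therefore $\nabla\psi=z_i$ on $C_i+z_i$.

It remains to find a disc of radius $\rho_i$ in $C_i$ centred at $y_i$. Since $y_i$ is the barycentre of $\chi_i$,
$$h(\theta):=\frac1{2\mu_i}\int|\theta\cdot(y-y_i)|\chi_i=\frac1{\mu_i}\int(\theta\cdot(y-y_i))_+\chi_i\le\max_{y\in C_i}\theta\cdot(y-y_i).$$
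So the symmetric convex body $Z$ with support function $h$ satisfies $y_i+Z\subset C_i$.

By John's theorem there is a centred ellipsoid $\mathcal E$ with $\mathcal E\subset Z\subset\sqrt d\,\mathcal E$. Let $s_1\le s_2\le\cdots$ be its semi-axes, with directions $e_1,e_2,\dots$. Then $h(e_1),h(e_2)\le\sqrt d\,s_2$. By Markov's inequality, at least half the mass of $\chi_i$ lies where $|e_j\cdot(y-y_i)|\le8\sqrt d\,s_2$ for both $j=1,2$. Since $\chi_i\le1$,
$$\tfrac12|B(0,1)|\,C_d^2R^{d-2}\rho_i^2=\tfrac12\mu_i\le(16\sqrt d\,s_2)^2(2R)^{d-2}.$$
For $C_d$ large this gives $s_2\ge\rho_i$. Then $\mathcal E\cap e_1^\perp$ contains the centred disc of radius $\rho_i$. ∎

Let $\kappa_r$ be a standard nonnegative even mollifier supported in $B(0,r)$.

**Lemma 3.2.** In Lemma 3.1, if $r\le\ell\le\rho_i/6$ and $|x-x_i|\le2\ell$, then
$$\Delta(\kappa_r*\psi)(x)\le1+C\frac{\ell^2}{r\rho_i}.$$

*Proof.* Subtract from $\psi$ its tangent affine function at $x_i$. The result $\tilde\psi$ vanishes on $D_i$ together with its gradient, so $0\le\tilde\psi\le\frac12\operatorname{dist}(\cdot,D_i)^2$.

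Let $e$ be a unit vector parallel to $D_i$, and let $|y-x_i|\le3\ell$. Then $\tilde\psi(y\pm\rho_ie/2)\le9\ell^2/2$, and convexity gives $|\partial_e\tilde\psi(y)|\le9\ell^2/\rho_i$. Hence $\partial_e^2(\kappa_r*\psi)(x)\le C\ell^2/(r\rho_i)$. The second derivative in the direction normal to $D_i$ is at most $1$. ∎

## 4. The virial estimate for $1/2<s_c<1$

Here necessarily $d\ge2$. Since $(d-2)(p-1)<4$, we can fix $\eta\in(0,1/10]$ so that
$$\alpha:=\frac{d-2+9\eta}2\qquad\text{satisfies}\qquad\alpha(p-1)+2\eta(p+1)\le2.\tag{4.1}$$

Given $\delta\in(0,1)$, put $k_\delta=(6/\delta)^{1/\eta}$. Fix a smooth radial $\zeta_1:\mathbb R^d\to[0,1]$ that vanishes for $|x|\le3$, equals $1$ near infinity, and satisfies $|x||\nabla\zeta_1|\le\delta$. Set $\zeta_L=\zeta_1(\cdot/L)$ for $L\ge1$, and $\zeta_0\equiv1$. Finally let
$$e_L(t)=\int_{|x|\ge L}|u(t)|^2+\frac1{1+L}.$$

**Proposition 4.1.** There is a constant $C_*\ge1$ with the following property. Let $u$ be a solution on a compact interval $\mathcal T$, let $\delta\in(0,1)$ and $k\ge k_\delta$, and put
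$$Z=1+k^2|\mathcal T|+\int_{\mathcal T}K\,dt,\qquad R=C_*(k^{-\eta}Z)^{1/2}.$$
Let $L=0$ or $L\ge\max(1,R)$. Then there is a function $J:\mathcal T\to\mathbb R$ such that
$$\Big|J-\operatorname{Im}\int(1-\zeta_L)\,\bar u\,x\cdot\nabla u\Big|\le C_\delta R\,(1+K)^{1/2},\tag{4.2}$$
and, for $t<t'$ in $\mathcal T$,
$$J(t')-J(t)\le\int_t^{t'}\Big[2G+c_p\int_{|x|\ge L}|u|^{p+1}+C\delta(1+K)+C_\delta k^2e_L\Big]d\tau.\tag{4.3}$$

*Proof.* Write $\zeta=\zeta_L$ and $\Omega=\{|x|\ge2L\}$. For $n\ge0$ define
$$k_n=2^nk,\qquad r_n=k_n^{\eta-1},\qquad \ell_n=k_n^{2\eta-1},\qquad\rho_n=k_n^{4\eta-1}.$$
Then $k_n^{-1}\le r_n\le\ell_n\le\rho_n/6$, and $\sum_nk_n^{-\eta}\le Ck^{-\eta}\le C\delta$.

**Step 1. Frequency decomposition.** Take real even functions $\varpi_0\in C_c^\infty(\mathbb R^d)$ and $\varpi\in C_c^\infty(\mathbb R^d\setminus\{0\})$ with $\varpi_0(\xi)^2+\sum_{n\ge1}\varpi(2^{-n}\xi)^2=1$.

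Let $P_n$ be the Fourier multiplier with symbol $\pi_n$, where $\pi_0=\varpi_0(\cdot/k)$ and $\pi_n=\varpi(\cdot/k_n)$ for $n\ge1$. Let $\Gamma_n^{jl}$ have symbol $\xi_l\,\pi_n\partial_j\pi_n$. Since $\sum_{n\le m}\pi_n^2=\varpi_0(\cdot/k_m)^2$, as $m\to\infty$ we have
$$\sum_{n\le m}P_n^2\to1,\qquad\sum_{n\le m}\Gamma_n^{jl}\to0\qquad\text{strongly on }L^s,\ 1<s<\infty.\tag{4.4}$$

We will use the commutator expansion
$$P_nA[b]P_n=A[b]P_n^2+\partial_jb_l\,\Gamma_n^{jl}+\mathcal R_n[b],\qquad\|\mathcal R_n[b]\|_{L^s\to L^s}\le Ck_n^{-1}\|\nabla^2b\|_\infty.\tag{4.5}$$
To prove it, let $h$ be the kernel of $P_n$ and let $g=P_nf$. Then
$$[P_n,A[b]]g(x)=\int h(x-y)\Big\{(b(y)-b(x))\cdot\nabla g(y)+\tfrac12(\operatorname{div}b(y)-\operatorname{div}b(x))g(y)\Big\}dy.$$
The linear Taylor term of $b(y)-b(x)$ at $x$ contributes $\partial_jb_l(x)\Gamma_n^{jl}f(x)$. The rest has $L^s$ norm at most
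$$C\|\nabla^2b\|_\infty\big(\||z|^2h\|_1\|\nabla g\|_s+\||z|h\|_1\|g\|_s\big)\le Ck_n^{-1}\|\nabla^2b\|_\infty\|f\|_s .$$

**Step 2. The concentration sets.** Let $W_n$ be the vector of multipliers $\big(P_n,\ P_n^2,\ k_n^{-1}\nabla P_n^2,\ (\Gamma_n^{jl})_{j,l}\big)$. Put
$$w_n=W_nu,\qquad g_n(x)=\sup_{t\in\mathcal T}|w_n(t,x)|^2,\qquad B_n=\{g_n>k_n^{2\alpha}\}.$$
The sets $B_n$ are open. For $n\ge1$, Bernstein's inequality gives $\|w_n\|_\infty\le Ck_n^{(d-2)/2}K^{1/2}$. So there is $n_*\ge1$ with $B_n=\emptyset$ for $n\ge n_*$. No constant below depends on $n_*$.

Let $t_1=\min\mathcal T$. By the equation,
$$g_n\le|w_n(t_1)|^2+2\int_{\mathcal T}|w_n|\big(|\Delta w_n|+|W_nF(u)|\big)dt .$$
The product $\|w_n\|_2\|\Delta w_n\|_2$ is at most $CK$ for $n\ge1$, and at most $Ck^2$ for $n=0$. The operators $W_n$ are uniformly bounded on every $L^s$, so $\int|w_n||W_nF(u)|\le C(N_p+N_q)$. By (2.1), therefore, $\int g_n\le CZ$.

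The function $w_n$ has frequencies of size at most $Ck_n$. A reproducing formula and Cauchy–Schwarz give
$$g_n(x)\le Ck_n^d\int(1+k_n|x-y|)^{-d-1}g_n(y)\,dy.$$
Sum this over a maximal $k_n^{-1}$-separated subset $X_n$ of $B_n$. We get $\#X_n\le CZk_n^{d-2\alpha}=CZk_n^{2-9\eta}$, and hence
$$\sum_n\#X_n\,\rho_n^2\le Ck^{-\eta}Z.$$

Apply Lemma 3.1 to all these points, giving radius $\rho_n$ to those of $X_n$. For $C_*$ large we obtain $\psi$ with $0\le\nabla^2\psi\le\mathrm{Id}$ and $|x-\nabla\psi|\le R$. Since $\ell_n^2/(r_n\rho_n)=k_n^{-\eta}$, Lemma 3.2 gives
$$\Delta(\kappa_{r_n}*\psi)(x)\le1+C\delta\qquad\text{if }\operatorname{dist}(x,B_n)\le\ell_n.\tag{4.6}$$

**Step 3. The vector fields.** Set
$$v=x-\zeta\nabla\psi=(1-\zeta)x+\zeta\,(x-\nabla\psi),\qquad v_n=\kappa_{r_n}*v .$$
These fields are bounded, and $v_n=x$ outside $\Omega$. Where $\nabla\zeta\ne0$ we have $|x|\ge R$, so $|\nabla\zeta||\nabla\psi|\le2\delta$. Thus
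$$\nabla v_n=\mathrm{Id}-H_n+O(\delta),\qquad 0\le H_n:=\kappa_{r_n}*(\zeta\nabla^2\psi)\le\nabla^2(\kappa_{r_n}*\psi)\le\mathrm{Id}.\tag{4.7}$$
Also $|v_n-v|\le Cr_n$, and $|\nabla^jv_n|\le C_jr_n^{1-j}$ for $j\ge1$.

Choose smooth $\theta_n:\mathbb R^d\to[0,1]$ that vanish on $B_n$, equal $1$ where $\operatorname{dist}(\cdot,B_n)\ge\ell_n$, and satisfy $|\nabla^j\theta_n|\le C_j\ell_n^{-j}$. Put $\sigma_{-1}=1$ and $\sigma_n=\theta_0\cdots\theta_n$. Since $\sum_{i\le n}\ell_i^{-1}\le C\ell_n^{-1}$, we have $|\nabla^j\sigma_n|\le C_j\ell_n^{-j}$.

For $0\le n\le n_*$ define
$$a_n=v_0+\sum_{0\le i<n}\sigma_i(v_{i+1}-v_i)=\sum_{0\le i<n}\sigma_{i-1}(1-\theta_i)v_i+\sigma_{n-1}v_n.\tag{4.8}$$
The last expression is a pointwise convex combination. Put $a=a_{n_*}$, and $a_n=a$ for $n>n_*$. These fields have four properties.

* **(a)** $a_n=x$ outside $\Omega$, $\ |a_n-(1-\zeta)x|\le CR$, and $|\nabla^ja_n|\le Cr_n^{1-j}$ for $j=2,3$.
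* **(b)** $|a-a_n|\le Cr_n$, and $a-a_n$ vanishes on the open set $B_n\cup\Omega^c$.
* **(c)** $\nabla a_n=\mathrm{Id}-\tilde H_n+O(\delta)$ with $0\le\tilde H_n\le\mathrm{Id}$.
* **(d)** $d-\operatorname{div}a\le1+C\delta$ on $\mathcal B:=\bigcup_nB_n$.

Properties (a) and (b) follow from (4.8) by summing geometric series, using $r_0\le R$.

For (c), note that $\nabla a_n$ is the convex combination of the $\nabla v_i$ with the coefficients in (4.8), plus $\sum_{i<n}\nabla\sigma_i\otimes(v_{i+1}-v_i)$. The latter sum is $O(\sum r_i/\ell_i)=O(\delta)$, so (4.7) applies.

For (d), note that $\sigma_{n_*-1}=0$ on $\mathcal B$. For $i<n_*$, the coefficient of $v_i$ is nonzero only within distance $\ell_i$ of $B_i$. There $\operatorname{tr}H_i\le1+C\delta$ by (4.6) and (4.7).

**Step 4. The functional.** Define the absolutely convergent sum
$$J=\sum_{n\ge0}\operatorname{Im}\int\overline{P_nu}\;a_n\cdot\nabla P_nu .$$
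Let $b=(1-\zeta)x$, so that $\|\nabla^2b\|_\infty\le C_\delta$. By (a), replacing every $a_n$ by $b$ changes $J$ by at most $CRK^{1/2}$. By (4.4) and (4.5),
$$\sum_nP_nA[b]P_nu=A[b]u+O_{L^2}(C_\delta/k).$$
Since $1/k\le R$, this proves (4.2).

**Step 5. Estimate away from the concentration sets.** Splitting $u$ at $|x|=L$ and using the decay of the kernel of $W_0$ gives
$$\|w_0\|_{L^2(\Omega)}^2\le Ce_L.\tag{4.9}$$
Let
$$S=\sum_{n\ge0}k_n^\eta|w_n|\mathbf 1_{\Omega\setminus B_n},\qquad s\in\{q+1,p+1\}.$$
By the definition of $B_n$ and by (4.1),
$$\int_{\Omega\setminus B_n}|w_n|^s\le k_n^{\alpha(p-1)}\|w_n\|_{L^2(\Omega)}^2\le k_n^{2-2\eta s}\|w_n\|_{L^2(\Omega)}^2 .$$
For $n\ge1$ this is at most $Ck_n^{-2\eta s}K$. For $n=0$ we use (4.9). The triangle inequality then gives
$$\|S\|_s\le C\delta K^{1/s}+C(k^2e_L)^{1/s}.\tag{4.10}$$

**Step 6. The time derivative.** Apply (2.3) with $f=P_nu$, $h=P_nF(u)$ and $b=a_n$, and sum over $n\le m$. By (a), (c) and (4.9), the linear terms total at most
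$$(2+C\delta)K+C\sum_{n\ge1}(r_nk_n)^{-2}\|\nabla P_nu\|_2^2+Ck^2e_L\le(2+C\delta)K+Ck^2e_L.\tag{4.11}$$

The nonlinear term is $2\operatorname{Re}\langle F(u),\sum_{n\le m}P_nA[a_n]P_nu\rangle$. By (4.5),
$$\begin{aligned}\sum_{n\le m}P_nA[a_n]P_nu={}&A[a]\sum_{n\le m}P_n^2u+\partial_j(a)_l\sum_{n\le m}\Gamma_n^{jl}u\\&+\sum_{n\le m}\Big\{A[a_n-a]P_n^2u+\partial_j(a_n-a)_l\,\Gamma_n^{jl}u\Big\}+\sum_{n\le m}\mathcal R_n[a_n]u.\end{aligned}$$

By (b) and (c), the sum of the terms in braces is pointwise at most $CS$. By (a) and (4.5), the last sum has $L^s$ norm at most $C\sum(k_nr_n)^{-1}\|u\|_s\le C\delta\|u\|_s$. Hölder's and Young's inequalities, with (2.1) and (4.10), show that the second line contributes at most
$$C\sum_{s\in\{q+1,p+1\}}\|u\|_s^{s-1}\big(\|S\|_s+\delta\|u\|_s\big)\le C\delta(1+K)+C_\delta k^2e_L.\tag{4.12}$$

By (4.4) and $u\in L^1(\mathcal T;W^{1,s})$, the first line converges to $A[a]u$ in $L^1(\mathcal T;L^s)$. After integration in time, its contribution therefore converges to the time integral of (2.4) with $b=a$ and $f=u$.

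To estimate that expression, first note that $\operatorname{div}a\le d+C\delta$ everywhere. The function $d-\operatorname{div}a$ vanishes outside $\Omega$ and is at most $1+C\delta$ on $\mathcal B$. On $\Omega\setminus\mathcal B$ it is bounded, and there $|u|\le\sum_n|P_n^2u|\le S$ a.e. Hence
$$2\operatorname{Re}\langle F(u),A[a]u\rangle\le d(\lambda c_qN_q-c_pN_p)+c_p\int_\Omega|u|^{p+1}+C\delta(1+K)+C\|S\|_{p+1}^{p+1}.$$
Combining this with (4.10)–(4.12) proves (4.3). ∎

## 5. The virial estimate for $0<s_c\le1/2$

**Proposition 5.1.** Let $0<s_c\le1/2$ and $\delta\in(0,1)$. For every solution there is a function $J$ on its lifespan with $|J|\le C_\delta K^{1/2}$ and
$$J(t')-J(t)\le\int_t^{t'}\big[2G+C\delta(1+K)\big]d\tau\qquad(t<t').$$

*Proof.* Write $x=(y,x')\in\mathbb R\times\mathbb R^{d-1}$, and put
$$\nu=\int|u|^2dx',\qquad j=\operatorname{Im}\int\bar u\,\partial_yu\,dx',\qquad\Phi(t,y)=\int_{-\infty}^y\nu .$$
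Then $\nu\in C_t(H^1\cap L^1)$, $j\in C_t(L^1\cap L^2)$ and $\partial_t\Phi=-2j$. Let $\mathcal M$ be the uncentred Hardy–Littlewood maximal function of $(\sqrt\nu)'$. Then $\|\mathcal M\|_2^2\le CK$.

**Step 1. Projection.** Fix $t$ and $\varepsilon>0$, and let $\Psi(y)=\int_0^y\Phi-\varepsilon y^2/2$. Write the least concave majorant of $\Psi$ as $\Psi+w$. Then $w\ge0$ is $C^1$, and it has compact support because $\nu\to0$ at infinity.

Put $g_\varepsilon=\Phi+w'$. It equals $\Phi$ on $\{w=0\}$, where $\nu\le\varepsilon$, and it has slope $\varepsilon$ on $\{w>0\}$. Thus it is Lipschitz, with $0\le g_\varepsilon'\le\varepsilon$ and $0\le g_\varepsilon\le M$.

Let tildes denote the same objects at another time. Integration by parts gives
$$\int(g_\varepsilon-\tilde g_\varepsilon)(w'-\tilde w')=-\int(\varepsilon-\tilde g_\varepsilon')w-\int(\varepsilon-g_\varepsilon')\tilde w\le0.$$
Equivalently,
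$$\|g_\varepsilon-\tilde g_\varepsilon\|_2^2\le\int(g_\varepsilon-\tilde g_\varepsilon)(\Phi-\tilde\Phi).\tag{5.1}$$

**Step 2. The set $\{w>0\}$.** For $l,r>0$, let $\tau_{l,r}$ be the tent function with support $[-l,r]$, apex at $0$ and integral $1$. Put
$$\mu_{l,r}(y)=\int\tau_{l,r}(z)\nu(y+z)\,dz,\qquad\mu=\sup_{l,r>0}\mu_{l,r}\ge\nu .$$
We have $w(y)>0$ exactly when some chord of $\Psi$ passes strictly above $\Psi(y)$. As $\Psi''=\nu-\varepsilon$, this means $\mu(y)>\varepsilon$.

Let $\nu_-$ and $\nu_+$ be the means of $\nu$ over $[y-l,y]$ and $[y,y+r]$. Then
$$\mu_{l,r}'(y)=\frac{2(\nu_+-\nu_-)}{l+r},\qquad|\sqrt{\nu_+}-\sqrt{\nu_-}|\le(l+r)\mathcal M(y).$$
Testing with $\tau_{2l,2l}$ and $\tau_{2r,2r}$ shows that $\nu_\pm\le4\mu(y)$. So $|\mu_{l,r}'|\le8\sqrt\mu\,\mathcal M$, uniformly in $l,r$. Hence $\mu$ is locally absolutely continuous and $|\mu'|\le8\sqrt\mu\,\mathcal M$.

**Step 3. Averaging.** Let $\varepsilon_1=\delta^{2/(p-1)}$ and $\varepsilon_0=e^{-1/\delta}\varepsilon_1$, and define
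$$a=\delta\int_{\varepsilon_0}^{\varepsilon_1}g_\varepsilon\,\frac{d\varepsilon}{\varepsilon^2}.$$
Then $0\le a\le C_\delta$ and $0\le a'\le1$. With $\bar\mu=\min(\max(\mu,\varepsilon_0),\varepsilon_1)$, Steps 1 and 2 give
$$a'=\delta\Big[\log\frac{\bar\mu}{\varepsilon_0}+\nu\Big(\frac1{\bar\mu}-\frac1{\varepsilon_1}\Big)\Big].$$
On $\{\mu\ge\varepsilon_1\}$ we have $a'=1$, and $a''=0$ a.e. Elsewhere $\nu\le\mu\le\bar\mu$, so
$$|a''|\le\delta\,\frac{|\mu'|+|\nu'|}{\bar\mu}\le C\delta\frac{\mathcal M}{\sqrt{\bar\mu}}.$$
Hence $a''\in L^2$ and $\int|a''\nu'|\le C\delta K$.

**Step 4. The virial inequality.** Let $J_1(t)=\int a(t)j(t)\,dy$. Then $|J_1|\le C_\delta K^{1/2}$. By (5.1), $\|a(t+h)-a(t)\|_2=O(|h|)$, so $J_1$ is continuous.

Since $\Phi(t+h)-\Phi(t)=-2h\,j(t+h)+o(h)$ in $L^2$, (5.1) also gives
$$\int(a(t+h)-a(t))\,j(t+h)\le o(h)\qquad(h\downarrow0).$$
So the upper right Dini derivative $D^+J_1(t)$ is at most the derivative computed with the weight frozen at $a(t)$.

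The standard virial identity for $H^1$ solutions, namely (2.3) combined with (2.4), extends to this weight by mollification. It yields
$$\begin{aligned}D^+J_1&\le2\int a'|\partial_yu|^2+\frac12\int a''\nu'\,dy+\int a'\big(\lambda c_q|u|^{q+1}-c_p|u|^{p+1}\big)\\&\le2\|\partial_yu\|_2^2+C\delta K+\lambda c_qN_q-c_pN_p+c_p\int_{\{\nu(y)<\varepsilon_1\}}|u|^{p+1}.\end{aligned}$$

Since $(d-1)(p-1)\le4$, the Gagliardo–Nirenberg inequality in $\mathbb R^{d-1}$ gives
$$\int|u|^{p+1}dx'\le C\nu^{(p-1)/2}\Big(\nu+\int|\nabla_{x'}u|^2dx'\Big).$$
This is trivial when $d=1$. The integral over $\{\nu<\varepsilon_1\}$ is therefore at most $C\delta(1+K)$.

Integrate in time, repeat the construction in each coordinate direction, and put $J=J_1+\dots+J_d$. ∎

## 6. Proofs of Theorems A and B

### Proof of Theorem B(1)

We claim that there are $\gamma,C_1>0$ such that
$$Y^{1+\gamma}\le C_1\big(1+K(t_1)+K(t_2)\big),\qquad Y:=\int_{t_1}^{t_2}K\,dt,\quad 0\le t_2-t_1\le4.\tag{6.1}$$

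For $s_c\le1/2$ this holds with $\gamma=1$, by (2.2) and Proposition 5.1 with a small fixed $\delta$.

For $s_c>1/2$, use Proposition 4.1 with $L=0$ and with $\delta$ fixed so that $C\delta\le c_0/2$. By (2.2), for every $k\ge k_\delta$,
$$Y\le C_2k^2+Ck^{-\eta/2}(k^2+Y)^{1/2}\big(1+K(t_1)+K(t_2)\big)^{1/2}.$$
If $Y\ge2C_2k_\delta^2$, the choice $k^2=Y/(2C_2)$ gives (6.1) with $\gamma=\eta/2$. For smaller $Y$, (6.1) is trivial.

Now fix $t_1\ge0$ and let $Y(t)=\int_{t_1}^tK$. Suppose that $Y(t_1+3)^{1+\gamma}\ge2C_1(1+K(t_1))$. Then (6.1) gives $Y^{1+\gamma}\le2C_1Y'$ on $[t_1+3,t_1+4]$. Integrating gives $Y(t_1+3)^\gamma\le2C_1/\gamma$. So in all cases
$$\int_{t_1}^{t_1+3}K\,dt\le C(1+K(t_1))^{1/(1+\gamma)}\le\tfrac12K(t_1)+C.\tag{6.2}$$

Starting from $\tau_0=0$, we can thus choose $\tau_{i+1}\in[\tau_i+1,\tau_i+2]$ with $K(\tau_{i+1})\le\frac12K(\tau_i)+C$. Then $\limsup_iK(\tau_i)\le2C$. Every unit interval in $[0,\infty)$ lies in some $[\tau_i,\tau_i+3]$, so (6.2) proves (1). ∎

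### Proof of Theorem B(2)

Suppose the statement fails. After a time translation, $G(u(t))\le-\varepsilon<0$ for all $t\ge0$. Constants may now depend on $u$. By part (1),
$$\int_0^TK\,dt\le CT\qquad(T\ge1).\tag{6.3}$$

*The case $s_c\le1/2$.* By (2.2) and $G\le-\varepsilon$, we have $2G\le-2c(1+K)$ for some $c>0$. Proposition 5.1 with small $\delta$ gives $J(t)\le J(0)-ct$. Hence $K(t)\gtrsim t^2$ for large $t$, which contradicts (6.3).

*The case $s_c>1/2$.* We first show that there are $c,e_*>0$ such that, for all $t$ and $L$,
$$e_L(t)\le e_*\quad\Longrightarrow\quad2G+c_p\int_{|x|\ge L}|u|^{p+1}\le-3c(1+K).\tag{6.4}$$
If $K\ge1+2C_0/c_0$, this follows from (2.2). Otherwise $\|u(t)\|_{H^1}\le C$, and the Hölder and Sobolev inequalities give $\int_{|x|\ge L}|u|^{p+1}\le Ce_L^\vartheta$ for some $\vartheta>0$. Then (6.4) follows from $G\le-\varepsilon$.

Fix $\delta$ so that $C\delta\le c$ in (4.3), and take $k=k_\delta$. Let $L=\Lambda T$, with $\Lambda\ge1$ to be chosen.

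Let $\chi$ be a cutoff that vanishes for $|x|\le L/2$, equals $1$ for $|x|\ge L$, and has $|\nabla\chi|\le C/L$. Then $\frac d{dt}\int\chi|u|^2\le CK^{1/2}/L$. By (6.3),
$$\sup_{[0,T]}e_L\le C/\Lambda+o(1)\qquad(T\to\infty).$$
Fix $\Lambda$ so large that $e_L\le e_*$ and $C_\delta k^2e_L\le c$ on $[0,T]$ for all large $T$.

Apply Proposition 4.1 on $[0,T]$. By (6.3), $R=O(T^{1/2})$, so $L\ge\max(1,R)$ for large $T$. From (4.3) and (6.4) we get $J(t)\le J(0)-ct$ on $[0,T]$.

Write $(1-\zeta_L)x=\nabla\varphi$ with $\varphi$ radial and $\varphi(0)=0$. Then
$$0\le\varphi\le C_\delta\min(|x|,L)^2,\qquad|\nabla\varphi|\le C_\delta\min(|x|,L).$$
Put $V=\frac12\int\varphi|u|^2$, so that $V'=\operatorname{Im}\int(1-\zeta_L)\bar u\,x\cdot\nabla u$. By dominated convergence, $V(0)=o(T^2)$ and $V'(0)=o(T)$. By (4.2),
$$V'(t)\le V'(0)-ct+CT^{1/2}(1+K(t))^{1/2}.$$
Integrating and using (6.3) gives
$$0\le V(T)\le o(T^2)-\tfrac c2T^2+O(T^{3/2}).$$
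This is false for large $T$. ∎

### Proof of Theorem A

Let $\beta=d(p-1)/2>2$. As in [1], consider
$$H:=E-\frac G\beta=\Big(\frac12-\frac1\beta\Big)K+\frac{\lambda(p-q)}{(q+1)(p-1)}N_q .$$
Since $E<I(M)$, the continuous function $G(u(t))$ never vanishes. If it is positive, then $H\le E$ bounds $K$, and $u$ is global.

Suppose it is negative. Put $f=u(t)$ and $f^\mu=\mu^{d/2}f(\mu\,\cdot)$. Since $G(f^\mu)>0$ for small $\mu$, there is $\mu\in(0,1)$ with $G(f^\mu)=0$. Therefore
$$I(M)\le E(f^\mu)=H(f^\mu)\le H(f)=E-G(f)/\beta .$$
So $G(u(t))\le-\beta(I(M)-E)<0$ throughout the lifespan. By Theorem B(2), neither $u(t)$ nor $\bar u(-t)$ exists on all of $[0,\infty)$. ∎

## 7. Proof of Theorem C

Let $f(s)=s^q-s^p$. We use the following known facts.

* For each $\omega\ge0$, the equation $-\Delta u+\omega u+f(u)=0$ has a unique positive radial solution $u_\omega$ decreasing to zero, and $u_\omega\to U$ in $\dot H^1$ as $\omega\downarrow0$, where $U$ is the solution for $\omega=0$ [6].
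* As $r\to\infty$, $U(r)$ is comparable to $r^{-2/(q-1)}$ if $q<3$, to $r^{-1}(\log r)^{-1/2}$ if $q=3$, and to $r^{-1}$ if $q>3$. See [6] and the references there.
* For $q\ge7/3$, the map $\omega\mapsto M(u_\omega)$ is a decreasing bijection of $(0,\infty)$. Its inverse $\omega(m)$ gives the only positive solution of mass $m$, up to translation [10].
* $I$ is continuous, it is attained by a positive solution, and $I(m)\to E(U)$ as $m\to\infty$ [1].

**Step 1. The derivative of $I$.** Let $\omega=\omega(m)$, so that $I(m)=E(u_\omega)$. We have
$$I(\theta^2m)\le\max_{\mu>0}E\big((\theta u_\omega)^\mu\big),$$
with equality at $\theta=1$. By [1, Lemma 3.3 and the proof of Lemma 3.6], the right side is $C^1$ near $\theta=1$, with derivative $K+N_q-N_p=-\omega m$ there.

So at every $m$ the continuous function $I$ is touched from above by a $C^1$ function of slope $-\omega(m)/2$. Since $\omega(\cdot)$ is continuous, the resulting one-sided Dini inequalities give $I'=-\omega/2$. Hence
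$$I(m)-E(U)=\frac12\int_m^\infty\omega(m')\,dm'.\tag{7.1}$$

**Step 2. The mass at small frequency.** Choose $s_0>0$ so that $f(s)$ and $f(s)/s$ increase on $(0,s_0]$. Choose $r_0>0$ with $2U(r_0)\le s_0$. For small $\omega$ we have $\frac12U(r_0)\le u_\omega(r_0)\le2U(r_0)$.

On $\{r\ge r_0\}$, the operator $u\mapsto-\Delta u+\omega u+f(u)$ obeys the comparison principle for decaying functions with values in $[0,s_0]$. The function $2U$ is a supersolution.

The function $rU$ is convex and bounded on $[r_0,\infty)$, so $(rU)'\le0$ there. Hence $W=\frac12e^{-\sqrt\omega r}U$ is a subsolution:
$$\Delta W=\tfrac12e^{-\sqrt\omega r}\Big(f(U)+\omega U-\frac{2\sqrt\omega}r(rU)'\Big)\ge\omega W+f(W).$$
Thus $W\le u_\omega\le2U$ for $r\ge r_0$.

For $r\ge r_\omega:=\omega^{-1/2}$, comparison also gives $u_\omega\le2U(r_\omega)e^{1-r/r_\omega}$. The mass of $u_\omega$ in $\{r\le r_0\}$ stays bounded, and $U$ is decreasing. Therefore, as $\omega\downarrow0$,
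$$M(u_\omega)\asymp\int_{|x|\le r_\omega}U^2\asymp\begin{cases}\log r_\omega,&q=7/3,\\ r_\omega^{(3q-7)/(q-1)},&7/3<q<3,\\ r_\omega/\log r_\omega,&q=3,\\ r_\omega,&q>3.\end{cases}$$

Inverting gives $-\log\omega(m)\asymp m$ in the first case. In the other three cases $\omega(m)$ is comparable to $m^{-2(q-1)/(3q-7)}$, $(m\log m)^{-2}$ and $m^{-2}$ respectively. Substituting in (7.1) proves the theorem. ∎

## References

1. J. Bellazzini, L. Forcella, V. Georgiev, *Ground state energy threshold and blow-up for NLS with competing nonlinearities*, arXiv:2012.10977.
2. *Finite-time blowup for the 3D focusing cubic nonlinear Schrödinger equation*, arXiv:2611.40675.
3. *Finite-time blowup for focusing nonlinear Schrödinger equations with $0<s_c\le1/2$*, arXiv:2612.14554.
4. T. Cazenave, *Semilinear Schrödinger Equations*, Courant Lecture Notes 10, AMS, 2003.
5. D. Du, Y. Wu, K. Zhang, *On blow-up criterion for the nonlinear Schrödinger equation*, Discrete Contin. Dyn. Syst. 36 (2016).
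6. N. Fukaya, M. Hayashi, *Instability of algebraic standing waves for nonlinear Schrödinger equations with double power nonlinearities*, Trans. Amer. Math. Soc. 374 (2021).
7. R. T. Glassey, *On the blowing up of solutions to the Cauchy problem for nonlinear Schrödinger equations*, J. Math. Phys. 18 (1977).
8. N. Gozlan, N. Juillet, *On a mixture of Brenier and Strassen theorems*, Proc. Lond. Math. Soc. 120 (2020).
9. J. Holmer, S. Roudenko, *Divergence of infinite-variance nonradial solutions to the 3D NLS equation*, Comm. Partial Differential Equations 35 (2010).
10. H. Luo, *Uniqueness of positive normalized solutions for the double-power nonlinear Schrödinger equation in $\mathbb R^3$*, arXiv:2611.38524.
11. Y. Martel, *Blow-up for the nonlinear Schrödinger equation in nonisotropic spaces*, Nonlinear Anal. 28 (1997).
12. T. Ogawa, Y. Tsutsumi, *Blow-up of $H^1$ solution for the nonlinear Schrödinger equation*, J. Differential Equations 92 (1991).
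13. G. Alberti, M. Csörnyei, D. Preiss, *Structure of null sets in the plane and applications*, European Congress of Mathematics, EMS, 2005.
14. C. Villani, *Optimal Transport: Old and New*, Springer, 2009.
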